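# ON EMPIRICAL BAYES PREDICTION WITH REPEATED MEASUREMENTS AND UNKNOWN ERRORS

Claude

*Autonomous unpublished manuscript*

Empirical Bayes methods leave the prior unspecified, but usually require the error distribution to be known. When each unit is measured $p\ge2$ times, that requirement can be removed by regressing one measurement on the others. This device has been in use since 1957, but it learns the Bayes rule for only $p-1$ measurements. We show that, when the errors are additive and identically distributed, no measurement need be given up. A single rule attains the Bayes risk of all $p$ measurements, asymptotically, for every prior and every error distribution with finite variance. The errors need not be symmetric or have a density, their characteristic function may vanish, and the prior need not be identifiable. For bounded priors, and error densities with $\beta$ derivatives and approximately log-concave tails, we show that the minimax regret is $n^{-2\beta/(2\beta+1)+o(1)}$. This rate is attained without knowledge of $\beta$ or of the tails, and its exponent would not improve if the true values in the training sample were revealed. If the errors happen to be normal, the same rule has regret at most $n^{-1+o(1)}$. The method estimates the error distribution from differences of replicates, and divides by the estimate only in a coordinate where division is stable.

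**1. Introduction.** Many statistical analyses end with a prediction of the true value $X$ of each of a large number of units, from a vector $W$ of noisy measurements on that unit. The best predictor in mean square is the posterior mean, $E(X\mid W)$. Empirical Bayes methods learn this function from the other units. They make few assumptions about the distribution of $X$, but generally take that of the errors to be known.

Repeated measurements offer a way to dispense with this knowledge. One of the $p$ measurements on a unit is held out as an unbiased proxy for $X$, and is regressed on the remainder. What is learned is the posterior mean given $p-1$ measurements. Averaging over the choice of the held-out measurement helps, but leaves an excess risk that does not vanish as the number of units grows. In Section 4 we give an example where the limiting risk is an arbitrarily large multiple of the Bayes risk.

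Without structural assumptions some loss is unavoidable, as the binomial example of Robbins (1956) shows. For binary measurements with success probability $X$, the data determine only $p$ moments of $X$, whereas the posterior mean involves $p+1$. In this paper we ask whether the loss can be avoided in the classical model of additive errors, and if so, at what rate. As far as we know, the first question has not been answered without conditions that identify the prior, and the second has not been answered at all.

Our starting point is the idea of Delaigle, Hall and Meister (2008), who treated density deconvolution and errors-in-variables regression. Differences of replicates are free of $X$, so their empirical characteristic function estimates the squared modulus of the characteristic function of the errors. That estimate can be substituted into a formula designed for known errors, at no first-order cost provided the target is smooth enough. In Section 2 we apply this idea to the posterior mean. There are $p$ formulae into which the substitution can be made, and at each frequency one of them is stable. As a result we need no smoothness of the prior.

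Theoretical properties are given in Section 3. We show that all posterior moments are identified, and construct a rule that attains the Bayes risk whenever variances are finite. We then determine the exponent of the minimax regret over smoothness classes. It does not depend on $p$, and is the same as if the training sample contained the true values. Section 4 gives examples, and Section 5 contains the proofs.

The hold-out device goes back to Johns (1957) and Krutchkoff (1967). Modern versions include those of Coey and Cunningham (2019) and, in image restoration, Lehtinen et al. (2018). The closest earlier work is that of Ignatiadis, Saha, Sun and Muralidharan (2023), whose procedure targets the average of the $p$ posterior means obtained by leaving out one measurement. These methods allow the error distribution to vary among units, which ours does not.

For known normal errors, Jiang and Zhang (2009) obtained regret of order $n^{-1}$ up to logarithmic factors, and Polyanskiy and Wu (2021) showed that such factors are necessary. Estimation of the prior and the error distribution from replicates rests on a lemma of Kotlarski (1967). It has been studied by Li and Vuong (1998), Comte and Kappus (2015), Kurisu and Otsu (2022) and Chen and Zhang (2025), assuming that characteristic functions do not vanish. Capitao-Miniconi, Gassiat and Lehéricy (2024) assume instead that the prior has light tails. We compare these approaches with ours in Section 3.5.

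## 2. Models and methodology.

2.1. *A formula for the posterior mean.* The data are

$$W_{jk}=X_j+U_{jk},\qquad 1\le k\le p,\quad 1\le j\le n, \tag{2.1}$$

where $p\ge2$ is fixed and the $X_j$'s and $U_{jk}$'s are independent, with unknown distributions $G$ and $F$, respectively. The errors have mean zero.

Let $X$ and $W=(W_1,\dots,W_p)$, with $W_k=X+U_k$, refer to a further, independent unit, and let $U$ have distribution $F$. Put $\delta(w)=E(X\mid W=w)$. The regret of a rule $\hat\delta$ computed from the data is

$$\mathcal R(\hat\delta)=E\{\hat\delta(W)-X\}^2-E\{\delta(W)-X\}^2=E\{\hat\delta(W)-\delta(W)\}^2.$$

To predict the $X_j$'s themselves, apply to each unit the rule computed from the other units. The average excess risk is then the regret for sample size $n-1$.

For complex $z$ at which the expectations exist, define $\phi(z)=E(e^{zU})$, $\phi'(z)=E(Ue^{zU})$ and $\ell=\phi'/\phi$. Define $g$ and $g'$ in the same way for $X$. The function $E(Xe^{it\cdot W})$ is the Fourier transform of the measure $\delta(w)P(W\in dw)$, and so it is this function that we must estimate.

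Writing $X=W_k-U_k$ and using independence, we obtain, whenever the denominators are nonzero,

$$E(Xe^{it\cdot W})=E(W_ke^{it\cdot W})-\ell(it_k)\,E(e^{it\cdot W}), \tag{2.2}$$

$$\ell(is)=\frac{E\{W_1e^{is(W_1-W_2)}\}}{E\cos\{s(W_1-W_2)\}}-E(W_1). \tag{2.3}$$

Formula (2.2) is the Fourier form of Tweedie's formula for general additive errors; see Raphan and Simoncelli (2011). Formula (2.3) is a known variant of Kotlarski's identity; see Evdokimov and White (2012). Its denominator, $|\phi(is)|^2$, is the quantity that Delaigle, Hall and Meister (2008) estimate from differences.

That denominator can be arbitrarily small. However, we are free to choose $k$ in (2.2), and since $p\ge2$,

$$|E(e^{it\cdot W})|\le\prod_{k=1}^p|\phi(it_k)|\le\max_{k}|\phi(it_k)|^2. \tag{2.4}$$

If $k$ gives the largest denominator, then the factor multiplying $\ell(it_k)$ in (2.2) is no larger than that denominator, and the two cancel. If even the largest denominator is small, then so is $E(Xe^{it\cdot W})$, which we may estimate by zero. This observation underlies all our upper bounds.

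2.2. *Estimating the Fourier transform.* To obtain accuracy in the tails we allow exponential tilting, which preserves the product structure of the model. Given $a\in\mathbb R^p$ and $\lambda_1,\dots,\lambda_p>0$, put $\Lambda=\prod_k\lambda_k$ and $\zeta=a+it$. Define

$$A(t)=\frac{E(Xe^{\zeta\cdot W})}{\Lambda},\qquad \psi(t)=\frac{E(e^{\zeta\cdot W})}{\Lambda},\qquad B_k(t)=\frac{E(W_ke^{\zeta\cdot W})}{\Lambda},$$

$$q_k(s)=\frac{E[e^{a_k(W_1+W_2)}\cos\{s(W_1-W_2)\}]}{\lambda_k^2},\qquad c_k(s)=\frac{E\{W_1e^{a_k(W_1+W_2)+is(W_1-W_2)}\}}{\lambda_k^2},$$

$$d_{0k}=\frac{E(e^{a_kW_1})}{\lambda_k},\qquad d_{1k}=\frac{E\{(W_1-W_2)e^{a_kW_1}\}}{\lambda_k}.$$

Except for $A$, each of these is the mean of an observable variable. Put $L=\log n$. We estimate each mean by dividing the units into $\lceil L^2\rceil$ groups of equal size, discarding any remainder, and taking the median of the group averages, separately for real and imaginary parts [Nemirovsky and Yudin (1983)]. Denoting these estimators by hats, and taking ratios with zero denominator to be zero, let

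$$\hat\ell_k(s)=\frac{\hat c_k(s)}{\hat q_k(s)}-\frac{\hat c_k(0)}{\hat q_k(0)}+\frac{\hat d_{1k}}{\hat d_{0k}}.$$

With $k$ the first index that maximizes $\hat q_k(t_k)$, our estimator of $A$ is

$$\hat A(t)=\{\hat B_k(t)-\hat\ell_k(t_k)\hat\psi(t)\}\,I\{\hat q_k(t_k)\ge\rho\}. \tag{2.5}$$

The threshold $\rho>0$ is used as in Neumann (1997). Finally, we project $\hat A(t)$ and $\hat\psi(t)$ onto the disc $|z|\le n$. The *untilted* estimator is the one with $a=0$, each $\lambda_k=1$, and $\rho=L^2n^{-1/2}$.

2.3. *Two empirical Bayes rules.* For real $u$ and $v$, let $[u/v]_L$ be the point of $[-L,L]$ nearest to $u/v$ if $v>0$, and zero otherwise. For vectors, $|\cdot|$ denotes the maximum norm.

Our first rule is designed for arbitrary distributions. For $\iota\in\mathbb Z^p$ put $\pi_\iota(w)=\prod_k(1-|Lw_k-\iota_k|)_+$. These functions sum to 1. By Fejér's formula, $\pi_\iota(w)=\int H_\iota(t)e^{it\cdot w}dt$, where $\int|H_\iota|=1$. Let $\hat P_\iota$ be the sample mean of $\pi_\iota(W)$, and let $\hat A_\iota=\mathrm{Re}\int H_\iota\hat A$, with $\hat A$ untilted. Define

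$$\hat\delta_1(w)=\sum_{|\iota|\le L^2}\pi_\iota(w)\,[\hat A_\iota/\hat P_\iota]_L.$$

Our second rule is designed to attain optimal rates. Put

$$\epsilon=L^{-1/8},\qquad \rho=n^{-1/2+\sqrt\epsilon},\qquad \rho_1=n^{\sqrt\epsilon}\rho.$$

The tilts are chosen from the first $n_1=\lfloor n/2\rfloor$ units. Let $N_u$ be the number of these units for which $W_{j1}\in[u-\frac12,u+\frac12)$, and put $\hat V(u)=\log(n_1/N_u)$. Define

$$\mathcal S=\{u\in\mathbb Z:|u|\le L^2,\ N_u\ge L^2\},\qquad \mathcal X=\{x\in\mathcal S:\hat V(x)\le(1-\epsilon)L\}.$$

For $x\in\mathcal X$, let $b(x)$ be the number of least absolute value such that

$$\hat V(u)\ge\hat V(x)+b(x)(u-x)-L^{2/3}\qquad\text{for all }u\in\mathcal S, \tag{2.6}$$

or zero if there is no such number. For a vector $x\in\mathcal X^p$ take

$$a_k=\tfrac12(1-\epsilon)b(x_k),\qquad \lambda_k=e^{a_kx_k-\hat V(x_k)/2},\qquad \sigma_x=e^{-\sum_k\hat V(x_k)/2},$$

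and compute $\hat A$ and $\hat\psi$ from the remaining units.

Fix an infinitely differentiable function $\chi_1$, compactly supported in $(-1,1)$ and equal to 1 on $[-\frac12,\frac12]$. Put $\chi(y)=\prod_k\chi_1(y_k)$, and define $H^a$ by $\chi(y)e^{-a\cdot y}=\int H^a(t)e^{it\cdot y}dt$. Then

$$T_x(\tau)\equiv E\{X\chi(W-x)e^{i\tau\cdot W}\}=\sigma_x\int H^a(t)e^{-it\cdot x}A(t+\tau)\,dt. \tag{2.7}$$

Let $\hat T_x$ be the right-hand side with $\hat A$ in place of $A$, and let $\Omega_r=\{\tau:\prod_k(1+\tau_k^2)^{1/2}\le r\}$. Using hard thresholding [Donoho and Johnstone (1994)], put

$$\hat\nu_x(w)=\mathrm{Re}\,\frac1{(2\pi)^p}\int_{\Omega_n}e^{-i\tau\cdot w}\,\hat T_x(\tau)\,I\{|\hat T_x(\tau)|\ge\rho_1\sigma_x\}\,d\tau.$$

Define $\hat f_x$ in the same way, with $\hat\psi$ in place of $\hat A$. Our second rule is

$$\hat\delta_2(w)=[\hat\nu_x(w)/\hat f_x(w)]_L\qquad\text{for }w\in x+[-\tfrac12,\tfrac12)^p,\quad x\in\mathcal X^p,$$

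and $\hat\delta_2(w)=0$ elsewhere. Neither rule uses any information about $F$ or $G$.

## 3. Theoretical properties.

3.1. *Identification and attainment of the Bayes risk.* Our first two results require only moment conditions.

THEOREM 3.1. *Let $r\ge1$ be an integer. Among pairs $(G,F)$ for which $E|X|^r+E|U|^r<\infty$ and $E(U)=0$, the distribution of $W$ determines $E(X^r\mid W)$ up to null sets.*

Thus the posterior mean and variance are identified whenever variances are finite. The prior itself need not be; see Section 4.2.

THEOREM 3.2. *If $E(X^2)+E(U^2)<\infty$, then $\mathcal R(\hat\delta_1)\to0$ as $n\to\infty$.*

Here $F$ and $G$ may be discrete or singular, and their characteristic functions may vanish on intervals.

3.2. *Estimating the risk of a given rule.* The risk of a rule $h$ is $E(X^2)-2E\{Xh(W)\}+E\{h(W)^2\}$. In comparing rules, only the middle term presents a difficulty. For known normal errors it is handled by Stein's identity. The next theorem provides a substitute for unknown errors. Put

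$$\|H\|_*=\sum_{\iota\in\mathbb Z^p}\ \sup_{t\in\iota+[0,1]^p}|H(t)|.$$

THEOREM 3.3. *Assume that $E(X^2)\le C_1$ and $E(e^{2b|U|})\le C_1$, where $b,C_1>0$. Let $\hat A$ be untilted. If $h(w)=\int H(t)e^{it\cdot w}dt$ and $\|H\|_*<\infty$, then for $n\ge n_0$,*

$$E\left|\int H\hat A-E\{Xh(W)\}\right|^2\le\mathrm{const.}\,\|H\|_*^2\,n^{-1}(\log n)^8,$$

*where $n_0$ and the constant depend only on $p$, $b$ and $C_1$.*

Up to logarithmic factors, this is the rate of a sample mean computed from the unobserved $X_j$'s. The bound does not involve the decay of the characteristic function of the errors, and does not deteriorate when $H$ is moved to high frequencies.

3.3. *Rates of convergence.* Let $V\ge0$ be a twice continuously differentiable convex function, with $V(0)=0$, $V''$ bounded, and $V(u)\to\infty$ as $|u|\to\infty$. For $\beta>0$ put $\|v\|_\beta^2=\int(1+s^2)^\beta|v^{\rm Ft}(s)|^2ds$, where $v^{\rm Ft}$ is the Fourier transform of $v$. Let $\mathcal F(\beta,V,C_1)$ be the class of zero-mean densities $f$ such that, for all real $u$,

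$$|\log f(u)+V(u)|\le C_1\{1+V(u)\}^{1/2}, \tag{3.1}$$

$$\|\chi_1(\cdot-u)f\|_\beta\le C_1e^{-V(u)/2}. \tag{3.2}$$

Condition (3.1) says that the tails are approximately log-concave, and between exponential and normal. The density may be asymmetric and multimodal, and nothing is assumed about zeros of its characteristic function. Let $\mathcal G(M)$ be the class of all distributions on $[-M,M]$.

THEOREM 3.4. *Let $\beta,M,C_1>0$, and let $V$ be as above. For all sufficiently large $n$,*

$$\sup_{G\in\mathcal G(M)}\ \sup_{f\in\mathcal F(\beta,V,C_1)}\mathcal R(\hat\delta_2)\le n^{-2\beta/(2\beta+1)+5(\log n)^{-1/16}}.$$

Although $\delta$ is a function of $p$ variables, the exponent is that of a univariate problem.

3.4. *Asymptotic optimality.* The exponent cannot be improved, even with considerably more information.

THEOREM 3.5. *Assume that $\mathcal F(\beta,V,C_1/2)$ is not empty, and let $G$ put mass $\frac12$ at each of $\pm M$. There exists $c>0$ such that, for all sufficiently large $n$,*

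$$\inf_{\breve\delta}\ \sup_{f\in\mathcal F(\beta,V,C_1)}\mathcal R(\breve\delta)\ge c\,n^{-2\beta/(2\beta+1)},$$

*where the infimum is over all rules that may depend on $G$, on the data (2.1), and on $X_1,\dots,X_n$.*

Theorems 3.4 and 3.5 show that the minimax regret is $n^{-2\beta/(2\beta+1)+o(1)}$, whether or not the true values in the training sample are observed.

3.5. *Discussion of different approaches.* An alternative is to estimate $G$ and $F$ and substitute the estimates into Bayes' formula. Existing guarantees for those estimates require assumptions that identify $G$, and so do not cover the setting of Theorem 3.2. They are also slow. With normal errors, even known ones, a prior density of finite smoothness can be estimated only at a logarithmic rate [Carroll and Hall (1988)]. Formula (2.5) avoids this step: it estimates $\ell$ only to the accuracy with which $\ell$ affects the posterior mean.

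The hold-out methods remain appropriate when the errors depend on $X$ or vary in distribution among units. Our results do not address those cases. We have also not determined the $n^{o(1)}$ factor in the minimax regret. The constants in Section 2.3 were chosen to keep the proofs short, and are not recommendations for finite samples.

## 4. Examples.

4.1. *The cost of holding out a measurement.* Take $p=2$, so that the averaged hold-out method targets

$$\bar\delta(W)=\tfrac12\{E(X\mid W_1)+E(X\mid W_2)\}.$$

If $X$ and $U$ are standard normal, then $\bar\delta$ has risk $3/8$, whereas the Bayes risk is $1/3$.

The gap can be much larger. Let $U$ have variance $v$ and be uniform on $N$ points whose nonzero differences are all distinct. Unless $W_1=W_2$, the difference $W_1-W_2$ reveals both errors. Predicting by $W_1$ in the remaining case shows that the Bayes risk is at most $v/N$. If $X$ is normal and its variance diverges, then $E(U_1\mid W_1)\to0$ in mean square, and the risk of $\bar\delta$ tends to $v/2$. By Theorem 3.2, $\hat\delta_1$ attains the Bayes risk in both examples.

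4.2. *An unidentified prior.* Let $f(u)$ be proportional to $(\sin u/u)^4$. This density has finite variance, and its characteristic function vanishes outside $(-4,4)$. Let the errors have density $f$. The prior densities $f(x)$ and $f(x)[1+\cos\{(4p+4)x\}]$ have the same characteristic function on $[-4p,4p]$, and so give the same distribution of $W$. No method can distinguish them, yet Theorems 3.1 and 3.2 apply.

4.3. *Common error distributions.* For every $\beta$ and sufficiently large $C_1$, the class $\mathcal F(\beta,V,C_1)$ contains a given centered normal density if $V$ is the corresponding quadratic. The same is true of centered normal location mixtures with bounded mixing distribution, and of the logistic density with $V(u)=2\log\cosh(u/2)$. In each case Theorem 3.4 gives

$$\sup_{G\in\mathcal G(M)}\mathcal R(\hat\delta_2)\le n^{-1+o(1)}.$$

For normal errors this is the exponent that is optimal when the error distribution is known [Jiang and Zhang (2009), Polyanskiy and Wu (2021)]. The Laplace density is covered for each $\beta<3/2$, with $V(u)=\log\cosh u$.

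## 5. Technical arguments.

Throughout, $C$ denotes a generic positive constant and $n$ is sufficiently large.

5.1. *Proof of Theorem* 3.1. Call a quantity known if it is determined by the distribution of $W$. The mean $E(X)=E(W_1)$ is known. For $2\le j\le r$, the expectation $E(W_1^{j-1}W_2)$ equals $E(X^j)$ plus a polynomial in moments of $X$ and $U$ of order less than $j$. Given $E(X^j)$ and those moments, $E(W_1^j)$ determines $E(U^j)$. By induction, all moments of $X$ and $U$ up to order $r$ are known.

Put $\gamma_j(s)=E(U^je^{isU})\phi(-is)$, so that $\gamma_0(s)=|\phi(is)|^2$. Since

$$E\{W_1^je^{is(W_1-W_2)}\}=\sum_{l=0}^j\binom jlE(X^{j-l})\gamma_l(s),$$

the functions $\gamma_0,\dots,\gamma_r$ are known. On the open set where $\gamma_0(t_1)>0$,

$$E(U_1^je^{it\cdot W})=E(e^{it\cdot W})\,\gamma_j(t_1)/\gamma_0(t_1).$$

Differentiating $r-j$ times in $t_1$ shows that $E(W_1^{r-j}U_1^je^{it\cdot W})$ is known there. Expanding $X^r=(W_1-U_1)^r$, we see that so is $E(X^re^{it\cdot W})$.

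Where $\gamma_0(t_1)=0$, the last expectation has the factor $\phi(it_1)=0$, and vanishes. Hence the Fourier transform of the finite signed measure $E(X^r\mid W=w)P(W\in dw)$ is known everywhere. $\square$

5.2. *Accuracy of $\hat A$.* Suppose $a$ and $\lambda$ are nonrandom, and the estimators in Section 2.2 use between $n/2$ and $n$ units. Assume that, for some $\Gamma\ge2$ and each $k$,

$$E(U^2)\le\Gamma,\qquad E\{(1+X^2)e^{4p|a||X|}\}\le\Gamma,\qquad E\{(1+U^2)e^{2a_kU}\}\le\Gamma\lambda_k^2. \tag{5.1}$$

LEMMA 5.1. *There are constants $C_0$ and $C$, depending only on $p$, with the following property. If (5.1) holds and $\Gamma^{C_0}Ln^{-1/2}\le\rho\le1$, then for each $t$ there is an event $\mathcal E(t)$, of probability at least $1-Ce^{-L^2/8}$, on which $|\hat\psi(t)-\psi(t)|\le\rho$ and*

$$|\hat A(t)-A(t)|\le\Gamma^C\rho\Big[1+\sum_k\{|\ell(a_k+it_k)|+|\ell(a_k)|\}\,I\{q_k(t_k)\ge\rho/2\}\Big]. \tag{5.2}$$

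*Outside $\mathcal E(t)$, both errors are at most $2n$.*

PROOF. For real $s$ with $|s|\le4p|a|$ we have $\Gamma^{-1}\le g(s)\le\Gamma$, the lower bound following from $g(s)g(-s)\ge1$. Put $\theta_k=g'(2a_k)/g(2a_k)$, so that $|\theta_k|\le\Gamma^2$. By independence, with the formulae involving $\ell(\zeta_k)$ holding when $\phi(\zeta_k)\ne0$,

$$q_k(t_k)=g(2a_k)|\phi(\zeta_k)|^2/\lambda_k^2,\qquad c_k(t_k)=q_k(t_k)\{\ell(\zeta_k)+\theta_k\},$$

$$d_{0k}=g(a_k)\phi(a_k)/\lambda_k,\qquad d_{1k}=d_{0k}\,\ell(a_k),\qquad A(t)=B_k(t)-\ell(\zeta_k)\psi(t).$$

In particular, the population version of $\hat\ell_k(t_k)$ equals $\ell(\zeta_k)$.

Since $|\phi(\zeta_k)|\le\phi(a_k)\le\Gamma^{1/2}\lambda_k$, we have

$$q_k(t_k)\le q_k(0)\le\Gamma^3d_{0k}. \tag{5.3}$$

Also, $\psi(t)$ and $A(t)$ equal $\prod_k\{\phi(\zeta_k)/\lambda_k\}$ multiplied by $g(\sum_k\zeta_k)$ and $g'(\sum_k\zeta_k)$, respectively. Put $Q=\max_kq_k(t_k)$. Bounding two factors of the product by $(\Gamma Q)^{1/2}$, and the others by $\Gamma^{1/2}$, gives the tilted form of (2.4):

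$$|\psi(t)|+|A(t)|\le\Gamma^CQ. \tag{5.4}$$

Since $Q\le\Gamma^2$, both $|\psi|$ and $|A|$ are at most $n$ if $C_0$ is large. Therefore projection does not increase the errors, and they never exceed $2n$.

By (5.1), each variable whose mean we estimate has second moment at most $\Gamma^C$. By Chebyshev's inequality, the real or imaginary part of a group average is within $\Gamma^CLn^{-1/2}$ of its mean with probability at least $\frac34$. By Hoeffding's inequality, the median has that accuracy with probability at least $1-e^{-L^2/8}$. Thus, if $C_0$ is large, there is an event $\mathcal E(t)$ of the stated probability on which all the means used in (2.5) are estimated to within $\eta=\rho/(4\Gamma^3)$. We work on that event.

If $\max_k\hat q_k(t_k)<\rho$, then $\hat A(t)=0$ and $Q\le2\rho$, so (5.2) follows from (5.4).

Otherwise, let $k$ be the chosen index and write $q=q_k(t_k)$. Then $q\ge\rho/2$ and $Q\le q+2\eta\le2q$. By (5.3), the population value of each denominator in $\hat\ell_k(t_k)$ is at least $q/\Gamma^3\ge2\eta$. If $u$ and $v$ are estimated to within $\eta\le|v|/2$, then $u/v$ is estimated to within $2\eta(1+|u/v|)/|v|$. Hence

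$$|\hat\ell_k(t_k)-\ell(\zeta_k)|\le\Gamma^C\eta\,\{1+|\ell(\zeta_k)|+|\ell(a_k)|\}/q.$$

By (5.4), $|\hat\psi(t)|\le\Gamma^Cq$. Substituting these two bounds into

$$\hat A-A=(\hat B_k-B_k)-\{\hat\ell_k(t_k)-\ell(\zeta_k)\}\hat\psi-\ell(\zeta_k)(\hat\psi-\psi),$$

we see that $q$ cancels, and (5.2) follows. $\square$

The function $\ell$ is large near zeros of $\phi$. The next lemma shows that this has little effect after integration.

LEMMA 5.2. *Let $h$ be analytic, with $|h|\le1$, in the strip $|\mathrm{Im}\,s|<b$. For each real interval $J$ of length 1,*

$$\int_J|h'/h|\,I(|h|\ge n^{-1})\,ds\le C_bL^2,$$

*where $C_b$ depends only on $b$.*

PROOF. It suffices to treat an interval of length at most $\min(1,b/2)$. By Cauchy's estimates, a Taylor polynomial $P$ about its midpoint, of degree at most $C_bL$, satisfies $|h-P|\le1/(2n)$ and $|h'-P'|\le1/(2n)$ on the interval. Where $|h|\ge n^{-1}$ we therefore have

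$$|h'/h|\le\tfrac12+\tfrac32|P'/P|\le\tfrac12+\tfrac32\sum_j|s-z_j|^{-1},$$

the $z_j$'s being the zeros of $P$. We also have $|h'/h|\le n/b$ there. The integral of $\min(|s-z|^{-1},n/b)$ over the interval is at most $C_bL$, uniformly in complex $z$. Summing over the zeros proves the lemma. $\square$

LEMMA 5.3. *Assume the conditions of Lemma 5.1, and that $E(e^{2b|U|})\le\Gamma$. If $\|H\|_*<\infty$, then*

$$\left|\int H(\hat A-A)\right|+\left|\int H(\hat\psi-\psi)\right|\le\|H\|_*\,(C_b\Gamma^CL^2\rho+R),$$

*where $R\ge0$ is a random variable satisfying $E(R^2)\le Cn^2e^{-L^2/8}$.*

PROOF. By the Cauchy–Schwarz inequality, $h_k(s)=\phi(a_k+is)/(\Gamma\lambda_k)$ satisfies the conditions of Lemma 5.2. If $q_k(s)\ge\rho/2$, then $|h_k(s)|^2\ge\rho/(2\Gamma^3)$, and so $h_k(0)\ge|h_k(s)|\ge n^{-1}$. In that case, convexity of $\log\phi$ on the real line gives

$$b\,|\ell(a_k)|\le\log\{\Gamma\lambda_k/\phi(a_k)\}\le L.$$

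Since $|\ell(a_k+is)|=|h_k'(s)/h_k(s)|$, Lemma 5.2 shows that the square bracket in (5.2) has integral at most $C_bL^2$ over each unit cube. This bounds the contribution from those $t$ for which $\mathcal E(t)$ holds.

The remaining contribution is at most $\|H\|_*R$, where $R=4n\|H\|_*^{-1}\int|H(t)|\,I\{\mathcal E(t)^c\}\,dt$. Minkowski's inequality gives the bound on $E(R^2)$. $\square$

We shall also use the following inequality, valid for $v>0$ and real $u,\hat u,\hat v$:

$$v\,\big|[\hat u/\hat v]_L-[u/v]_L\big|\le2|\hat u-u|+4L|\hat v-v|. \tag{5.5}$$

If $\hat v<v/2$, the left-hand side is at most $2Lv\le4L|\hat v-v|$. Otherwise, on the segment joining $(u,v)$ to $(\hat u,\hat v)$, the truncated ratio has Lipschitz constants $2/v$ and $2L/v$ in its two arguments.

5.3. *Proofs of Theorems* 3.2 *and* 3.3. For the untilted estimator, (5.1) holds with $\Gamma$ fixed, and $\rho=L^2n^{-1/2}$ satisfies the condition in Lemma 5.1. Since $E\{Xh(W)\}=\int HA$, Theorem 3.3 follows from Lemma 5.3.

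For Theorem 3.2, note that $\ell(0)=0$, and that $|\ell(is)|\le E|U|/|\phi(is)|\le C\rho^{-1/2}$ whenever $q_k(s)\ge\rho/2$. Lemma 5.1 then gives $\sup_tE|\hat A(t)-A(t)|\le C\rho^{1/2}$. Put $P_\iota=E\{\pi_\iota(W)\}$ and $A_\iota=E\{X\pi_\iota(W)\}$. Since $\int|H_\iota|=1$,

$$E|\hat A_\iota-A_\iota|+E|\hat P_\iota-P_\iota|\le C\rho^{1/2}. \tag{5.6}$$

Below we omit indices for which $P_\iota=0$, because they contribute nothing, almost surely.

For $v\in L^2(P_W)$, where $P_W$ is the distribution of $W$, define $\Pi_nv=\sum_\iota\pi_\iota E\{v(W)\pi_\iota(W)\}/P_\iota$. By Jensen's inequality, $\Pi_n$ is a contraction. If $v$ is bounded and uniformly continuous, then $\Pi_nv\to v$, because the supports of the $\pi_\iota$'s shrink. Such functions are dense, so $\Pi_n\delta\to\delta$ in $L^2(P_W)$.

Now $\Pi_n\delta=\sum_\iota\pi_\iota r_\iota$, where $r_\iota=A_\iota/P_\iota$. Put $\hat r_\iota=[\hat A_\iota/\hat P_\iota]_L$ for $|\iota|\le L^2$, and $\hat r_\iota=0$ otherwise. Again by Jensen's inequality,

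$$\int(\hat\delta_1-\Pi_n\delta)^2dP_W\le\sum_\iota P_\iota(\hat r_\iota-r_\iota)^2.$$

The terms with $|\iota|>L^2$ sum to at most $E\{X^2I(|W|>L-1)\}$. The others sum to at most

$$2\sum_{|\iota|\le L^2}P_\iota\big(\hat r_\iota-[A_\iota/P_\iota]_L\big)^2+2E\{(|X|-L)_+^2\}.$$

By (5.5) and (5.6), the first term here has mean $O(L^{2p+2}\rho^{1/2})$. All these bounds tend to zero. $\square$

5.4. *Proof of Theorem* 3.4. Constants now depend only on $p,\beta,V,C_1,M$ and $\chi_1$. Write $u\lesssim v$ if $u\le n^{C\epsilon}v$. Powers of $L$ and factors $e^{CL^{2/3}}$ are absorbed by this notation, since $\epsilon L=L^{7/8}$. For each fixed $C$ we have $n^{C\epsilon}=o(n^{\sqrt\epsilon})$.

*Step 1: The histogram.* The assumptions on $V$ imply that $V(u)\ge C^{-1}|u|-C$ and $V'(u)^2\le CV(u)$. Hence

$$|V(u+y)-V(u)|\le C\{1+V(u)\}^{1/2}\qquad\text{for }|y|\le M+1. \tag{5.7}$$

Let $p_u=P(u-\frac12\le W_1<u+\frac12)$, and let $f_W$ be the density of $W$. By (3.1) and (5.7), for $|w-x|\le\frac12$,

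$$|\log p_u+V(u)|\le C\{1+V(u)\}^{1/2},\qquad \Big|\log f_W(w)+\sum_kV(x_k)\Big|\le C\sum_k\{1+V(x_k)\}^{1/2}. \tag{5.8}$$

By Bernstein's inequality, with probability at least $1-n^{-2}$,

$$|N_u-n_1p_u|\le\tfrac12n_1p_u+\tfrac14L^2\qquad\text{for all integers }|u|\le L^2.$$

The complementary event contributes $O(L^2n^{-2})$ to the regret. From now on we condition on the first $n_1$ units, and assume that these inequalities hold.

For $u\in\mathcal S$ they give $\frac25\le N_u/(n_1p_u)\le2$. Together with (5.8), they imply:

(i) if $u\in\mathcal S$, then $V(u)\le2L$ and $|\hat V(u)-V(u)|\le C\sqrt L$;

(ii) if $u$ is an integer and $V(u)\le(1-\epsilon/8)L$, then $u\in\mathcal S$.

In particular, each integer outside $\mathcal X$ satisfies $V(u)\ge(1-2\epsilon)L$. Since $p_u\le e^{-(1-\epsilon)V(u)+C/\epsilon}$,

$$\sum_{u\notin\mathcal X}p_u\le e^{C/\epsilon}\,n^{-(1-2\epsilon)^2}\sum_ue^{-\epsilon V(u)}\lesssim n^{-1}.$$

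Thus the region outside the cubes indexed by $\mathcal X^p$ contributes $\lesssim n^{-1}$ to the regret. On the cube indexed by $x\in\mathcal X^p$, (5.8) and (i) give

$$\sigma_x^2\lesssim f_W(w). \tag{5.9}$$

*Step 2: The tilts.* Fix a scalar $x\in\mathcal X$. By convexity and (i), the slope $V'(x)$ satisfies (2.6). Therefore $b(x)$ satisfies (2.6), and $|b(x)|\le|V'(x)|\le C\sqrt L$.

Define the concave function

$$D(u)=b(x)(u-x)-V(u)+V(x),$$

which vanishes at $x$. Choose $u_-<0<u_+$ with $V(u_\pm)=(1-\epsilon/4)L$. Since $V(x)\le(1-3\epsilon/4)L$, we have $u_-<x<u_+$ and $V(u_\pm)-V(x)\ge\epsilon L/2$.

If $u\in[u_-,u_+]$, then the nearest integer to $u$ is in $\mathcal S$, by (5.7) and (ii). So (2.6) and (i) give $D(u)\le CL^{2/3}$. If $u>u_+$, then concavity of $D$ and convexity of $V$ give

$$D(u)\le CL^{2/3}\frac{u-x}{u_+-x}\le CL^{2/3}\frac{V(u)-V(x)}{V(u_+)-V(x)}\le\frac{CL^{2/3}}{\epsilon L}V(u)\le\frac\epsilon2V(u).$$

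The case $u<u_-$ is similar. With $\alpha=\frac12(1-\epsilon)b(x)$, it follows that for all real $u$,

$$2\alpha(u-x)-V(u)=(1-\epsilon)\{D(u)-V(x)\}-\epsilon V(u)\le CL^{2/3}-(1-\epsilon)V(x)-\tfrac12\epsilon V(u).$$

By (3.1), $f(u)\le e^{-(1-\epsilon/4)V(u)+C/\epsilon}$. Hence

$$E\{(1+U^2)e^{2\alpha U}\}\lesssim e^{2\alpha x-(1-\epsilon)V(x)}\int(1+u^2)e^{-\epsilon V(u)/4}du\lesssim e^{2\alpha x-\hat V(x)}.$$

This is the third condition in (5.1), with $\Gamma=n^{C\epsilon}$. The other two hold because $|X|\le M$, $|a|\le C\sqrt L$, and $E(e^{2b|U|})\le C$ for some fixed $b>0$. Our choice of $\rho$ satisfies the condition in Lemma 5.1. So Lemma 5.3 applies for each $x\in\mathcal X^p$.

*Step 3: Thresholding.* Fix $x\in\mathcal X^p$. Integrating by parts twice in each variable gives $|H^a(t)|\lesssim\prod_k(1+t_k^2)^{-1}$. Thus $\|H^a(\cdot-\tau)\|_*\lesssim1$, uniformly in $\tau$. By (2.7) and Lemma 5.3,

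$$e(\tau)\equiv|\hat T_x(\tau)-T_x(\tau)|\le\sigma_x\{\rho_1/4+R(\tau)\},$$

where $\sup_\tau E\{R(\tau)^2\}=O(n^{-B})$ for each $B>0$.

If $e(\tau)\le\rho_1\sigma_x/2$, then the error after thresholding is at most $\min(|T_x(\tau)|,2\rho_1\sigma_x)$. Otherwise it is at most $3e(\tau)\le6\sigma_xR(\tau)$.

Let $\nu(w)=\delta(w)f_W(w)=\int y\prod_kf(w_k-y)\,G(dy)$. Then $T_x$ is the Fourier transform of $\chi(\cdot-x)\nu$. By Minkowski's inequality, (3.2), (5.7) and (i),

$$\Big\{\int|T_x(\tau)|^2\prod_k(1+\tau_k^2)^\beta d\tau\Big\}^{1/2}\le M\sup_{|y|\le M}\prod_k\|\chi_1(\cdot-x_k+y)f\|_\beta\lesssim\sigma_x.$$

For $1\le r\le n$, the set $\Omega_r$ has volume at most $CrL^{p-1}$, and the last bound gives $\int_{\Omega_r^c}|T_x|^2\lesssim\sigma_x^2r^{-2\beta}$. Taking $r=n^{1/(2\beta+1)}$ and using Plancherel's theorem, we obtain

$$E\int\{\hat\nu_x-\chi(\cdot-x)\nu\}^2\lesssim\sigma_x^2(\rho_1^2r+r^{-2\beta})\lesssim\sigma_x^2\,n^{-2\beta/(2\beta+1)+4\sqrt\epsilon}.$$

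The same argument gives the same bound for $E\int\{\hat f_x-\chi(\cdot-x)f_W\}^2$.

*Step 4: Conclusion.* On the cube indexed by $x$ we have $\chi(\cdot-x)=1$ and $|\delta|\le M\le L$. By (5.5),

$$(\hat\delta_2-\delta)^2f_W\le CL^2\{(\hat\nu_x-\nu)^2+(\hat f_x-f_W)^2\}/f_W.$$

By (5.9) and Step 3, each cube contributes $\lesssim n^{-2\beta/(2\beta+1)+4\sqrt\epsilon}$ to the regret. There are at most $(2L^2+1)^p$ cubes, and $\sqrt\epsilon=L^{-1/16}$. The theorem follows. $\square$

5.5. *Proof of Theorem* 3.5. Take $f_0\in\mathcal F(\beta,V,C_1/2)$. By (3.1), $f_0$ is bounded away from zero and infinity on compact sets. Put $l=\min(1,M)$ and $r=\lceil n^{1/(2\beta+1)}\rceil$. Let $\kappa\not\equiv0$ be infinitely differentiable and compactly supported in $(0,1)$, with $\int\kappa=\int u\kappa(u)\,du=0$. For $\omega\in\{0,1\}^r$ define

$$f_\omega(u)=f_0(u)+c_0r^{-\beta}\sum_{j=1}^r\omega_j\,\kappa(ru/l-j+1).$$

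The sum is supported in $[0,l]$, and its norm $\|\cdot\|_m$ is at most $C_mr^m$ for each integer $m\ge0$. By interpolation, its norm $\|\cdot\|_\beta$ is at most $Cr^\beta$. Multiplication by a translate of $\chi_1$ is bounded in that norm. Hence, for small $c_0>0$, each $f_\omega$ is in $\mathcal F(\beta,V,C_1)$ and satisfies $f_0/2\le f_\omega\le2f_0$.

The posterior mean under $f_\omega$ is

$$\delta_\omega(w)=M\,\frac{\Theta-1}{\Theta+1},\qquad\text{where }\Theta=\prod_k\frac{f_\omega(w_k-M)}{f_\omega(w_k+M)}.$$

Let $S_j$ be the set on which $w_1-M\in[(j-1)l/r,\,jl/r)$ and $w_2,\dots,w_p\in[M+2,M+3]$. On $S_j$, the only factor in $\Theta$ that involves $\omega$ is $f_\omega(w_1-M)$, and it depends only on $\omega_j$. All the factors, and the density of $W$, are bounded away from zero and infinity there, uniformly in $j$, $r$ and $\omega$. Therefore the two possible restrictions of $\delta_\omega$ to $S_j$ are at squared $L^2(S_j)$ distance at least $c\,r^{-2\beta-1}$.

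Given a rule $\breve\delta$, let $\breve\omega_j$ indicate which of these two functions is nearer to it. Then

$$\mathcal R(\breve\delta)\ge c\,r^{-2\beta-1}\sum_jP_\omega(\breve\omega_j\ne\omega_j).$$

Observing the data and the $X_j$'s is equivalent to observing the $X_j$'s and the $np$ errors. If $\omega$ and $\omega'$ differ in one coordinate, the Kullback–Leibler divergence between the corresponding samples is therefore at most

$$np\int(f_\omega-f_{\omega'})^2/f_{\omega'}\le Cc_0^2\,n\,r^{-2\beta-1},$$

which is at most 1 for small $c_0$. Assouad's lemma [Tsybakov (2009), Theorem 2.12] states that, under this condition, $\max_\omega\sum_jP_\omega(\breve\omega_j\ne\omega_j)$ is at least an absolute constant multiple of $r$. The maximal regret is thus at least a constant multiple of $r^{-2\beta}$. $\square$
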